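\documentclass{article}
\usepackage[pdftex]{hyperref}
\hypersetup{colorlinks=true, urlcolor=gray, linkcolor=red, citecolor=blue}
\usepackage{amsmath,amsfonts,amsthm,amssymb,xcolor}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\newenvironment{pf}{\begin{proof}}{\end{proof}}

\title{On the Severi inequality for varieties with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

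\begin{abstract}
Let $X$ be a smooth projective variety of any dimension $n$ and let $L$ be a line bundle such that $K_X-L$ is effective. We show that $\vol(L)\geq(2-\delta)\,n!\,h^0(L)$ as soon as one Seshadri constant of $L$ exceeds a bound depending only on $n$ and $\delta$. If $\pi_1^{alg}(X)$ is generically large, we deduce the sharp inequality $\vol(K_X)\geq 2\,n!\,\limsup p_g(X_k)/\deg(X_k/X)$ along towers of \'etale covers converging to the algebraic universal cover. This removes the Albanese map from the Severi inequality of Pardini, Barja and Zhang. For example, $\vol(K_X)\geq 2\,n!\,\chi(K_X)$ whenever $\pi_1(X)$ is linear and generically large. Finally, we prove the $n$-dimensional form of a conjecture of M.~Reid: varieties of general type with $\vol(K_X)<(2-\delta)\,n!\,p_g(X)$ are covered by curves of bounded genus.
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
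\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $X$ be a smooth complex projective variety of dimension $n\geq1$. The global positivity of a line bundle $L$ on $X$, and its local positivity at a point $x$, are measured by the numbers
\[
\vol(L)=\limsup_{m\to\infty}\frac{n!\,h^0(mL)}{m^n},\qquad \epsilon(\|L\|;x)=\sup_{m\geq1}\frac{s(mL;x)}{m},
\]
where $s(mL;x)$ is the largest integer $s\geq-1$ for which $|mL|$ separates $s$-jets at $x$. Both numbers extend to $\Q$-divisors by homogeneity. The second one is the moving Seshadri constant. It equals Demailly's Seshadri constant $\epsilon(L;x)$ if $L$ is ample, or if $L$ is big and nef and $x$ is general, see \cite{Dem92} and Section 6 in \cite{ELMNP}.

A basic problem in the geography of varieties is to bound $\vol(K_X)$ from below in terms of the geometric genus $p_g(X)=h^0(K_X)$ or of $\chi(K_X)$. For varieties with enough holomorphic $1$-forms, the answer is the Severi inequality.

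\begin{thm}[Pardini \cite{Par} for $n=2$, Barja \cite{Bar}, Zhang \cite{Zha}]\label{Severi}
If $X$ has maximal Albanese dimension, then $\vol(K_X)\geq 2\,n!\,\chi(K_X)$.
\end{thm}

The proofs of this theorem use the multiplication maps of the Albanese variety. We show here that the constant $2\,n!$ is already forced by local positivity, with no assumption on the topology of $X$.

\begin{thm}\label{main}
For every $n\geq1$ and $\delta>0$ there is a number $N=N(n,\delta)$ with the following property. Let $X$ be a smooth projective variety of dimension $n$ and let $L$ be a line bundle with $h^0(K_X-L)>0$. If $\epsilon(\|L\|;x)\geq N$ at some point $x\in X$, then
\[
\vol(L)\geq(2-\delta)\,n!\,h^0(L).
\]
\end{thm}

For $n=1$ this is the leading term of Clifford's theorem. By the work of G.~Di Cerbo and L.~F.~Di Cerbo \cite{DD}, a large fundamental group produces arbitrarily large Seshadri constants on finite \'etale covers. In the limit the error $\delta$ then disappears. We use the following version of a notion of J.~Koll\'ar \cite{Kol}.

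\begin{defn}\label{tower}
A tower over $X$ is the sequence of \'etale covers $q_k:X_k\to X$ associated to a decreasing sequence of finite index normal subgroups $\Gamma_k\subset\pi_1(X)$. Its limit is the cover $\hat X\to X$ associated to $\bigcap_k\Gamma_k$. The tower is generically large if the positive dimensional compact irreducible subvarieties of $\hat X$ all map into a fixed countable union of proper subvarieties of $X$.
\end{defn}

Such a tower exists if $\pi_1^{alg}(X)$ is generically large, in particular if $\pi_1(X)$ is residually finite and generically large. It suffices to take for $\hat X$ the algebraic universal cover.

\begin{thm}\label{covers}
Let $q_k:X_k\to X$ be a generically large tower and let $L$ be a line bundle with $h^0(K_X-L)>0$. Then
\[
\vol(L)\geq 2\,n!\,\limsup_{k\to\infty}\frac{h^0(X_k,q_k^*L)}{\deg q_k}.
\]
In particular, $\vol(K_X)\geq2\,n!\,\limsup_k p_g(X_k)/\deg q_k$.
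\end{thm}

Theorem \ref{covers} contains Theorem \ref{Severi}. Indeed, a variety of maximal Albanese dimension has a generically large tower of abelian covers, and $p_g(X_k)\geq\chi(K_{X_k})=\chi(K_X)\deg q_k$ by generic vanishing \cite{GL} and semicontinuity. In general, the passage from $p_g$ to $\chi$ needs a vanishing theorem, which we do not prove here. Combining Theorem \ref{covers} with vanishing theorems from the literature, we obtain the following.

\begin{cor}\label{chi}
Suppose that $X$ has a generically large tower whose limit carries no non-zero $L^2$ holomorphic $p$-form for $p=n-2,n-4,\dots$. Then
\[
\vol(K_X)\geq2\,n!\,\chi(K_X).
\]
This applies in each of the following cases:
\begin{itemize}
\item[(a)] $\pi_1(X)$ is generically large and embeds in some $GL_m(\C)$;
\item[(b)] $\pi_1(X)$ is residually finite, and $X$ is K\"ahler hyperbolic or has a K\"ahler metric of non-positive sectional curvature.
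\end{itemize}
\end{cor}

Finally, Theorem \ref{main} constrains all varieties lying below the Severi line, including the simply connected ones.

\begin{thm}\label{geography}
For every $n\geq1$ and $\delta>0$ there is an integer $g=g(n,\delta)$ with the following property. If $X$ is a smooth projective $n$-dimensional variety of general type with
\[
\vol(K_X)<(2-\delta)\,n!\,p_g(X),
\]
then a general point of $X$ lies on an irreducible curve of geometric genus at most $g$.
\end{thm}

\begin{rem}
The constant $2\,n!$ is optimal in all of these statements. A double cover of an abelian variety branched along a smooth divisor in $|2\Theta|$, with $\Theta$ ample, has $\vol(K_X)=2\Theta^n=2\,n!\,\chi(K_X)$. A double cover $f:X\to\PP^n$ branched along a smooth hypersurface of degree $2(d+n+1)$, $d\geq1$, has $K_X=f^*\OO(d)$, so that
\[
\vol(K_X)=2d^n<2\,n!\binom{d+n}{n}=2\,n!\,p_g(X).
\]
Here $\epsilon(K_X;x)\geq d$ at a general point, and the curves in a covering family satisfy $2g-2\geq d$. Thus one cannot take $\delta=0$ in Theorems \ref{main} and \ref{geography}.
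\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Motivations and preliminaries}\label{preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%

The classical lower bounds for the volume have coefficients much smaller than $2\,n!$. If the canonical map is generically finite, Kobayashi \cite{Kob} proves $\vol(K_X)\geq2(p_g-n)$. If it is birational, the Castelnuovo bound of Harris \cite{Har} raises the coefficient of $p_g$ to $n+1$. The coefficient $2\,n!$ appears in Theorem \ref{Severi} and in the Clifford--Severi inequalities of Barja, Pardini and Stoppino \cite{Bar,BPS}. These results rest on Pardini's covering trick: an ample class pulled back from an abelian variety becomes highly divisible on suitable \'etale covers. For a general fundamental group no such divisibility is available.

For surfaces, Reid predicted that the line $K^2=4\chi$ is significant regardless of the irregularity. He conjectured in \cite{Rei79} that below this line $\pi_1^{alg}$ is finite or commensurable with the fundamental group of a curve. In \cite{Rei90} he conjectured that surfaces with $K^2\leq(4-\delta)\chi$ and $\chi\gg0$ have a pencil of curves of bounded genus. We refer to \cite{MP} for a survey. Theorems \ref{covers} and \ref{geography} are the forms of these two predictions in arbitrary dimension. To see the second connection, note that on a minimal surface the curves of Theorem \ref{geography} satisfy $K\cdot C\leq2g-2$. By the Hodge index theorem they have $C^2=0$ once $K^2>(2g-2)^2$.

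Our replacement for divisibility is the growth of Seshadri constants in towers, established in \cite{DD} and studied for irregular varieties in \cite{DL}. We control Seshadri constants at very general points by the following result.

\begin{thm}[Ein--K\"uchle--Lazarsfeld \cite{EKL}]\label{EKL}
Let $H$ be a big and nef line bundle on $X$ and let $\alpha>0$. Suppose that $H^d\cdot Z\geq(d\alpha)^d$ for every irreducible subvariety $Z\subseteq X$ of dimension $d\geq1$ not contained in a given countable union of proper subvarieties. Then $\epsilon(H;x)\geq\alpha$ for very general $x\in X$.
\end{thm}

When the Seshadri constant is large, counting lattice points in an Okounkov body \cite{LM} easily gives $\vol(L)\geq(1-\delta)\,n!\,h^0(L)$. The difficulty is the factor $2$. Suppose that $|L|$ is free, and let $\Sigma$ be the intersection of $n$ general members. Since $K_X-L$ is effective, the residue theorem gives a linear relation among the values on $\Sigma$ of the sections of $(n+1)L$. Given a matrix $\Phi$ of sections of $(n-1)L$ with rank at most $r$, this relation makes the images of $\Phi$ and of its transpose orthogonal, in two dual spaces of dimension at most $rL^n$. We construct $\Phi$ so that both images have dimension at least about $r\,n!\,h^0(L)$.

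The matrix $\Phi$ is a tensor product of $n-1$ Koszul differentials, one for each root of the Eulerian polynomial $A_n$. Recall that $A_n$ is defined by
\begin{equation}\label{Euler}
E_n(t):=\sum_{j\geq1}j^nt^j=\frac{tA_n(t)}{(1-t)^{n+1}},\qquad\text{so that}\quad E_n=tE_{n-1}'.
\end{equation}
It has degree $n-1$, with $A_n(0)=1$ and $A_n(1)=n!$. By Rolle's theorem and induction, its roots are negative, simple, and different from those of $A_{n-1}$.

Several ingredients come from elsewhere. Koszul homology of linear series goes back to Green \cite{Gre}, and its binomial asymptotics are discussed in \cite{EEL}. The use of Koszul matrices to bound the size of a finite set is the method of Koszul flattenings of Landsberg and Ottaviani \cite{LO}. The image of $\Phi$ plays the role of an Ulrich sheaf in the sense of \cite{ES}. The degeneration in Proposition \ref{boxes} is a polyhedral homotopy as in \cite{HS}.

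The paper is organized as follows. In Section \ref{Koszul} we construct $\Phi$ on a product of projective lines. In Section \ref{proofs} we transplant it to $X$ and prove Theorems \ref{main} and \ref{geography}. Section \ref{large} contains the proofs of Theorem \ref{covers} and Corollary \ref{chi}.

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Koszul complexes and Eulerian polynomials}\label{Koszul}
%%%%%%%%%%%%%%%%%%%%%%%%%%

Given positive integers $\mathbf b=(b_1,\dots,b_n)$, let $P_{\mathbf b}$ be the space of polynomials in $z_1,\dots,z_n$ of degree at most $b_i$ in $z_i$. The goal of this section is the following statement.

\begin{prop}\label{model}
Let $n\geq1$ and $0<\eta<1$. There exist $\mathbf b$, polynomials $s_1,\dots,s_n$ and $v=(v_1,\dots,v_w)$ in $P_{\mathbf b}$, a finite set $\Sigma_0\subset(\C^*)^n$ of transverse common zeros of the $s_i$, an integer $r\geq1$, and an $l'\times l$ matrix $\Phi$ of homogeneous forms of degree $n-1$ in $w$ variables, such that:
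\begin{itemize}
\item[(i)] $\Phi$ has rank at most $r$ at every point of $\C^w$;
\item[(ii)] the linear map
\[
P_{\mathbf b}^{\oplus l}\longrightarrow\bigoplus_{y\in\Sigma_0}\C^{l'},\qquad f\longmapsto\big(\Phi(v(y))f(y)\big)_{y},
\]
and the analogous map defined by the transpose $\Phi^T$ both have rank at least $(1-\eta)\,r\,n!\dim P_{\mathbf b}$.
\end{itemize}
\end{prop}

We begin with some notation. Let $V$ be a vector space of dimension $w\geq1$. By a module we mean, unless otherwise stated, a finite dimensional graded module $M=\bigoplus M_j$ over $\Sym V$. We write $h_M(t)=\sum\dim M_j\,t^j$ and $M(-i)_j=M_{j-i}$. Consider the Koszul differential
\[
\partial:\wedge^pV\otimes M\longrightarrow\wedge^{p-1}V\otimes M,
\]
and grade $\wedge^pV\otimes M$ by the degree in $M$. Let $Z_p$ be the kernel of $\partial$, let $B_p=B_p(M)$ be the quotient of $\wedge^pV\otimes M$ by $Z_p$, and let $H_p=H_p(M)$ be the homology. Then $B_0=0$, and there are exact sequences of modules
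\begin{equation}\label{sequences}
0\to Z_p\to\wedge^pV\otimes M\to B_p\to0,\qquad 0\to B_{p+1}(-1)\to Z_p\to H_p\to0.
\end{equation}

A \emph{weighted module} is a formal finite sum of modules with positive real coefficients. All operations and numerical invariants are extended to weighted modules by linearity. For a real number $\rho>0$ we set
\[
\kappa_\rho(M)=\sum_p\frac{\rho^p}{(1+\rho)^w}\dim H_p(M),\qquad \Delta_\rho M=\sum_p\frac{\rho^p}{(1+\rho)^w}\,B_p(M).
\]
The first is a number, at most $\dim M$. The second is a weighted module.

\begin{defn}
A \emph{family} is a sequence of spaces $V$ and weighted modules $M$ over $\Sym V$, indexed by an integer $\nu\to\infty$, such that the degrees of $M$ lie in a fixed finite interval and $h_M$ converges to a polynomial $h$. We call $h$ the limit of the family. The family is \emph{exact at} $\rho$ if $\kappa_\rho(M)\to0$.
\end{defn}

We omit $\nu$ from the notation. The symbols $o$ and $O$ refer to $\nu\to\infty$. The first lemma divides the limit by a linear factor without losing exactness at the other roots.

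\begin{lem}\label{divide}
Let $M$ be a family with limit $h$ which is exact at $\rho$. Then $\Delta_\rho M$ is a family with limit $h/(1+t/\rho)$. If $M$ is also exact at $\sigma\neq\rho$, then $\Delta_\rho M$ is exact at $\sigma$.
\end{lem}

\begin{pf}
Summing the Hilbert series in (\ref{sequences}) with the weights $\rho^p/(1+\rho)^w$, we find $h_M=(1+t/\rho)\,h_{\Delta_\rho M}+o(1)$. This proves the first claim. The long exact sequences of Koszul homology associated to (\ref{sequences}) give
\begin{align*}
|\kappa_\sigma(B_p)-\sigma\kappa_\sigma(Z_p)|&\leq(1+\sigma)\tbinom wp\kappa_\sigma(M),\\
|\kappa_\sigma(Z_p)-\kappa_\sigma(B_{p+1})|&\leq(1+\sigma^{-1})\dim H_p.
\end{align*}
The factor $\sigma$ on the left of the first line appears because the connecting map goes from $H_i(B_p)$ to $H_{i-1}(Z_p)$. Summing with the same weights as before, we obtain
\[
\Big|1-\frac\sigma\rho\Big|\,\kappa_\sigma(\Delta_\rho M)\leq(1+\sigma)\big(\kappa_\sigma(M)+\kappa_\rho(M)\big),
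\]
and the second claim follows.
\end{pf}

Next, we study Koszul complexes which vary over $\PP^1$. Fix $\sigma>0$ and put $\tau=\sigma/(1+\sigma)$. For an integer $b\geq1$, let $W=V\otimes H^0(\PP^1,\OO(b))$. Evaluation gives an exact sequence
\[
0\to G\to W\otimes\OO\xrightarrow{\ e\ }V\otimes\OO(b)\to0,\qquad G\cong\OO(-1)^{\oplus wb}.
\]
For a module $M$, the map $e$ defines a Koszul differential on
\[
\CC(M)=\bigoplus_{p,j}\wedge^pW\otimes M_j\otimes\OO(jb),
\]
which preserves the total degree $p+j$. The functor $\CC$ is exact, and we apply it also to complexes of modules. If $\CC=\bigoplus_m\CC_m$ is a complex of bundles on $\PP^1$ decomposed by total degree, we set
\[
\|\CC\|=(1+\sigma)^{-\dim W}\sum_m\sigma^m\dim\mathbb H^\bullet(\PP^1,\CC_m),
\]
where $\mathbb H^\bullet$ is the sum of all the hypercohomology groups. This number is invariant under quasi-isomorphisms and subadditive in filtrations. Whenever we tensor with an exterior power, its degree is added to the total degree.

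Writing $\CC(M)(d)=\CC(M)\otimes\OO(d)$, we have
\begin{align}
\|\CC(M(-i))(d)\|&=\sigma^i\,\|\CC(M)(d+ib)\|,\label{shift}\\
\|\CC(M)(d)\|&\leq\textstyle\sum_j\sigma^j\,|jb+d+1|\dim M_j,\label{upper}\\
\|\CC(M)(d')\|&\leq\|\CC(M)(d)\|+|d-d'|\,h_M(\sigma),\label{Lipschitz}\\
\|\CC(M)(d)\|&\geq|(d+1)h_M(-\sigma)-b\sigma h_M'(-\sigma)|.\label{lower}
\end{align}
Here (\ref{shift}) is immediate and (\ref{upper}) is the termwise bound. Inequality (\ref{Lipschitz}) comes from the sequence $0\to\OO(-1)\to\OO\to\OO_y\to0$ for a point $y$, and (\ref{lower}) from the Euler characteristics of the $\CC_m$. We also need the estimate
\begin{equation}\label{binomial}
\sum_g\binom ug\frac{\sigma^g}{(1+\sigma)^u}\,\big|g-\lfloor\tau u\rfloor\big|\leq\sqrt u+1,
\end{equation}
which holds because this binomial distribution has mean $\tau u$ and variance at most $u$.

Now let $M$ be a family with limit $h$, and fix integers $b=b(\nu)$ with $w=o(b)$. We say that $M$ is \emph{balanced} if there are integers $d=d(\nu)$ with $\|\CC(M)(d)\|=o(b)$. If $h(-\sigma)\neq0$, then (\ref{lower}) forces
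\begin{equation}\label{slope}
\frac db\longrightarrow\frac{\sigma h'(-\sigma)}{h(-\sigma)}.
\end{equation}
The next lemma is the main step of the construction.

\begin{lem}\label{balanced}
Let $M$ be a family with limit $h$ such that $h(-\sigma)\neq0$, and suppose that $M$ is exact at some $\rho\neq\sigma$. If $\Delta_\rho M$ is balanced, then $M$ is balanced.
\end{lem}

\begin{pf}
Choose $d$ with $\|\CC(\Delta_\rho M)(d)\|=o(b)$. By Lemma \ref{divide} and (\ref{slope}) we have $d=O(b)$. We must show that
\[
\mu:=\inf_{d'\in\mathbb Z}\|\CC(M)(d')\|=o(b).
\]

Fix $p$ with $1\leq p\leq w$. Let $F_p\subset\wedge W\otimes\OO$ be the graded subbundle locally spanned by products with fewer than $p$ factors outside $G$. Define
\[
\begin{array}{lll}
\mathcal P=F_p,& I_p=\{i\mid 0\leq i<p\}&\text{if }\sigma>\rho,\\[2pt]
\mathcal P=(\wedge W\otimes\OO)/F_p,& I_p=\{i\mid p\leq i\leq w\}&\text{if }\sigma<\rho.
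\end{array}
\]
The powers of the ideal generated by $G$ filter $\mathcal P$, with graded pieces
\[
\wedge^gG\otimes\bigoplus_{i\in I_p}\wedge^iV\otimes\OO(ib),\qquad 0\leq g\leq wb.
\]
Consider the complex $\CC(M)\otimes\mathcal P$, with the differential of $\CC(M)$. In each degree $\mathcal P$ is a sum of line bundles. Hence, for every $d'$,
\begin{equation}\label{below}
\|\CC(M)\otimes\mathcal P(d')\|\geq\mu\,(1+\sigma)^{wb}\sum_{i\in I_p}\binom wi\sigma^i.
\end{equation}

We now bound the same number from above, working with one summand of $M$ at a time. Identify $\wedge W\otimes\wedge W$ with $\wedge(W\oplus W)$. The automorphism $(x,y)\mapsto(x+y,y)$ of $W\oplus W$ preserves the subbundle $(W\otimes\OO)\oplus G$, and therefore it preserves $\wedge W\otimes F_p$. It transforms the Koszul differential defined by $e(x)$ into the one defined by $e(x)+e(y)$. Thus $\CC(M)\otimes\mathcal P$ is isomorphic to the complex with the same terms in which both copies of $W$ act on $M$.

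Since $e$ vanishes on $G$, the above filtration of $\mathcal P$ is compatible with the new differential. The graded pieces are the complexes $\wedge^gG\otimes\CC(T)$, where $T$ is the truncated Koszul complex with terms $\wedge^iV\otimes M(-i)$, $i\in I_p$. By (\ref{sequences}), in both cases the homology of $T$ has a filtration with quotients $B_p(-p)$ and $H_i(-i)$, $i\in I_p$. By (\ref{shift}), the left side of (\ref{below}) is then at most
\[
\sum_g\binom{wb}g\sigma^g\Big(\sigma^p\|\CC(B_p)(d'+pb-g)\|+\sum_{i\in I_p}\sigma^i\|\CC(H_i)(d'+ib-g)\|\Big).
\]
Take $d'=d-pb+\lfloor\tau wb\rfloor$. Apply (\ref{Lipschitz}) to the first term, (\ref{upper}) to the others, and then (\ref{binomial}). Since $d$ and $\sqrt{wb}$ are $O(b)$, comparison with (\ref{below}) gives
\begin{multline*}
\mu\sum_{i\in I_p}\binom wi\sigma^i\leq\sigma^p\Big(\|\CC(B_p)(d)\|+C\sqrt{wb}\,\dim B_p\Big)\\
+Cb\sum_{i\in I_p}\sigma^i\,(1+|i-p|)\dim H_i,
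\end{multline*}
with $C$ independent of $p$ and $\nu$.

Finally, multiply by $(\rho/\sigma)^p(1+\rho)^{-w}$ and sum over $1\leq p\leq w$. On the left keep only the term $i=p-1$ if $\sigma>\rho$, and only the term $i=p$ if $\sigma<\rho$. The result is at least $c\mu$, where $c>0$ depends only on $\rho$ and $\sigma$. On the right, the choice of $I_p$ ensures that
\[
(\rho/\sigma)^p\sigma^i=\rho^i\theta^{|i-p|}\quad\text{for }i\in I_p,\qquad\text{where }\theta=\min\{\rho/\sigma,\sigma/\rho\}<1.
\]
We conclude that
\[
c\mu\leq\|\CC(\Delta_\rho M)(d)\|+C\sqrt{wb}\,\dim\Delta_\rho M+Cb\,\kappa_\rho(M)\sum_{m\geq0}(1+m)\theta^m.
\]
Each of the three terms is $o(b)$.
\end{pf}

We apply these lemmas to $Y=(\PP^1)^n$, polarized by $H=\OO(b_1,\dots,b_n)$ with
\[
b_i=\nu^{3^i},\qquad \nu\geq2.
\]
Put $c_n=b_1\cdots b_n$ and $V_n=H^0(Y,H)=P_{\mathbf b}$. Let $\vartheta=\OO(-1,\dots,-1)$, and consider the infinite dimensional graded $\Sym V_n$-module
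\[
R^{(n)}=\bigoplus_{j\geq1}H^0(Y,\vartheta\otimes H^j).
\]
Its Hilbert series is $c_nE_n(t)$. No bundle $\vartheta\otimes H^j$ has intermediate cohomology, and there are no sections for $j\leq0$. So $R^{(n)}$ is Cohen--Macaulay of dimension $n+1$. Choose general $s_0,\dots,s_n\in V_n$. They form a regular sequence, and
\[
\bar R^{(n)}=R^{(n)}/(s_0,\dots,s_n)R^{(n)}
\]
has Hilbert series $c_n\,tA_n(t)$. We regard $\bar R^{(n)}$ as a module over $\Sym\bar V_n$, where $\bar V_n\subset V_n$ is a complement to the span of the $s_i$. Its Koszul homology is that of $R^{(n)}$ with respect to $V_n$.

\begin{prop}\label{exact}
The family $c_n^{-1}\bar R^{(n)}$ is exact at every $\sigma$ with $A_n(-\sigma)=0$.
\end{prop}

\begin{pf}
We argue by induction on $n$. For $n=1$ there is nothing to prove. Let $n\geq2$ and $A_n(-\sigma)=0$. Put
\[
M=c_{n-1}^{-1}\bar R^{(n-1)},\qquad V=\bar V_{n-1},\qquad b=b_n.
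\]
Then $w=o(b)$, and the limit $h=tA_{n-1}$ does not vanish at $-\sigma$. By induction and Lemma \ref{divide}, we can apply $\Delta_\rho$ successively for the $n-2$ roots $-\rho$ of $A_{n-1}$, each family being exact at the remaining ones. The last family has limit $t$, so it is balanced by (\ref{upper}) with $d=-b-1$. Going back with Lemma \ref{balanced}, we find that $M$ is balanced.

By (\ref{Euler}), the derivative of $h(t)/(1-t)^n$ vanishes at $-\sigma$. This says that $\sigma h'(-\sigma)/h(-\sigma)=-n\tau$. By (\ref{slope}) and (\ref{Lipschitz}) we get
\begin{equation}\label{critical}
\|\CC(M)(-\lfloor\tau nb\rfloor-1)\|=o(b).
\end{equation}

Write $V_{n-1}=V'\oplus V$, where $V'$ is the $n$-dimensional span of the regular sequence. Then $V_n=W'\oplus W$, with $W'=V'\otimes H^0(\OO(b))$. Since $R^{(n)}_j=R^{(n-1)}_j\otimes H^0(\OO(jb-1))$, the Koszul complex of $R^{(n)}$ is the complex of global sections of
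\[
\bigoplus_{j\geq1}\wedge W'\otimes\wedge W\otimes R^{(n-1)}_j\otimes\OO(jb-1).
\]
These bundles have no $H^1$, so the Koszul homology of $R^{(n)}$ is the hypercohomology of this complex. Filter $\wedge W'\otimes\OO$ by the powers of the ideal generated by
\[
G'=\ker\big(W'\otimes\OO\to V'\otimes\OO(b)\big)\cong\OO(-1)^{\oplus nb}.
\]
The Koszul complex of $R^{(n-1)}$ with respect to $V'$ resolves $\bar R^{(n-1)}$. Hence the graded pieces are quasi-isomorphic to $\wedge^gG'\otimes\CC(\bar R^{(n-1)})(-1)$. Using (\ref{Lipschitz}), (\ref{binomial}) and (\ref{critical}), we obtain
\begin{align*}
\sum_{p,j}\frac{\sigma^{p+j}\dim H_p(\bar R^{(n)})_j}{(1+\sigma)^{\dim W+nb}}
&\leq c_{n-1}\sum_g\binom{nb}g\frac{\sigma^g}{(1+\sigma)^{nb}}\,\|\CC(M)(-g-1)\|\\
&=o(c_{n-1}b)=o(c_n).
\end{align*}
Since $1\leq j\leq n$ and $\dim\bar V_n=\dim W+nb-1$, it follows that $\kappa_\sigma(\bar R^{(n)})=o(c_n)$.
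\end{pf}

\begin{pf}[Proof of Proposition \ref{model}]
Write $A_n(t)=\prod_{i=1}^{n-1}(1+t/\rho_i)$, $R=R^{(n)}$ and $\bar R=\bar R^{(n)}$. Let $v_1,\dots,v_w$ be a basis of $\bar V_n$. The Koszul differential from $\wedge^p$ to $\wedge^{p-1}$ is a matrix $\partial_p$ of linear forms in $w$ variables, of rank at most $\binom{w-1}{p-1}$ at every point. For $\mathbf p\in\{1,\dots,w\}^{n-1}$ consider the Kronecker product
\[
\Phi_{\mathbf p}=\partial_{p_1}\otimes\dots\otimes\partial_{p_{n-1}},
\]
which for $n=1$ is the matrix $(1)$. It has degree $n-1$, and rank at most $r_{\mathbf p}=\prod_i\binom{w-1}{p_i-1}$ at every point. Let $m_{\mathbf p}$ be the rank of the map $\bar R_1^{\oplus l}\to\bar R_n^{\oplus l'}$ defined by $\Phi_{\mathbf p}(v)$. This is the dimension of the degree one part of $B_{p_{n-1}}\cdots B_{p_1}(\bar R)$.

By Proposition \ref{exact} and Lemma \ref{divide}, the family $c_n^{-1}\Delta_{\rho_{n-1}}\cdots\Delta_{\rho_1}\bar R$ has limit $t$. With the weights $\pi_{\mathbf p}=\prod_i\rho_i^{p_i}(1+\rho_i)^{-w}$, we therefore have
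\[
\sum_{\mathbf p}\pi_{\mathbf p}m_{\mathbf p}=(1+o(1))\,c_n,\qquad\sum_{\mathbf p}\pi_{\mathbf p}r_{\mathbf p}=\prod_i\frac{\rho_i}{1+\rho_i}=\frac1{A_n(1)}=\frac1{n!}.
\]
Moreover $c_n/\dim P_{\mathbf b}\to1$. Thus for large $\nu$ there is a $\mathbf p$ with
\[
m_{\mathbf p}\geq(1-\eta)\,r_{\mathbf p}\,n!\dim P_{\mathbf b}.
\]
We take $\Phi=\Phi_{\mathbf p}$ and $r=r_{\mathbf p}$.

The Koszul complex of $s_0,\dots,s_n$ on $Y$ identifies $\bar R_j$ with the kernel of
\[
H^n(Y,\vartheta\otimes H^{j-n-1})\longrightarrow H^n(Y,\vartheta\otimes H^{j-n})^{\oplus(n+1)}.
\]
Since $\vartheta^2=K_Y$, Serre duality gives $\bar R_j\cong\bar R_{n+1-j}^*$, compatibly with multiplication. So the map $\bar R_1^{\oplus l'}\to\bar R_n^{\oplus l}$ defined by $\Phi^T(v)$ is dual to the one defined by $\Phi(v)$, and it also has rank $m_{\mathbf p}$.

Finally, let $\Sigma_0$ be the zero scheme of $s_1,\dots,s_n$. By Bertini's theorem it is reduced and contained in $(\C^*)^n$. Since $R$ is Cohen--Macaulay, an element of $R_n$ which vanishes on $\Sigma_0$ lies in $(s_1,\dots,s_n)R$, and so is zero in $\bar R_n$. The space $\bar R_1=R_1$ consists of the polynomials of degree less than $b_i$ in $z_i$, and it is contained in $P_{\mathbf b}$. Hence both maps in (ii) have rank at least $m_{\mathbf p}$.
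\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main results}\label{proofs}
%%%%%%%%%%%%%%%%%%%%%%%%%%

Order $\N^n$ first by total degree and then lexicographically. Let $U\subset X$ be a coordinate polydisc, with a trivialization of $L$ on $U$. Given $x\in U$, we expand sections in power series in the translated coordinates $z$ centered at $x$. The initial exponent of a non-zero section is the smallest exponent in its expansion, and it is additive in products. Let $A_x(L)\subset\N^n$ be the set of initial exponents of sections of $L$. It has exactly $h^0(L)$ elements. We need two standard properties of this set.

\begin{lem}\label{staircase}
Let $x\in U$ be very general. If $a\in A_x(L)$ and $0\leq a_i'\leq a_i$ for all $i$, then $a'\in A_x(L)$.
\end{lem}

\begin{pf}
Let $F$ be the vector of holomorphic functions on $U$ given by a basis of $H^0(L)$. Then $a\notin A_x(L)$ if and only if the derivative $F^{(a)}(x)$ is a linear combination of the $F^{(c)}(x)$ with $c<a$. For very general $x$, this holds if and only if $F^{(a)}$ is such a combination with meromorphic coefficients on $U$. Differentiating the relation shows that the complement of $A_x(L)$ is stable under adding elements of $\N^n$.
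\end{pf}

\begin{lem}\label{count}
Let $D$ be a $\Q$-divisor and let $e_1,\dots,e_n>0$ satisfy $\sum e_i<\epsilon(\|D\|;x)$. Then $\vol(L+D)/n!$ is at least the Lebesgue measure of the set $S=A_x(L)+\prod_i[0,e_i]$.
\end{lem}

\begin{pf}
For sufficiently divisible $m$, the system $|mD|$ separates jets of order $\lfloor m\sum e_i\rfloor$ at $x$. Hence every lattice point of $mS$ is the initial exponent of a product $f^mg$, with $f\in H^0(L)$ and $g\in H^0(mD)$. Now let $m\to\infty$.
\end{pf}

Fix $\eta$ and the data of Proposition \ref{model}. We tile $\N^n$ by the boxes
\[
Q_\beta=a_\beta+\prod_i\{0,\dots,b_i\},\qquad a_\beta=\big(\beta_1(b_1+1),\dots,\beta_n(b_n+1)\big),\qquad\beta\in\N^n.
\]
Each box has $\dim P_{\mathbf b}$ elements.

\begin{prop}\label{boxes}
Suppose that $h^0(K_X-L)>0$. Let $J$ be the set of $\beta$ such that $Q_\beta\subset A_x(L)$. Then
\[
\vol(L)\geq2(1-\eta)\,n!\,|J|\dim P_{\mathbf b}.
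\]
\end{prop}

\begin{pf}
We may assume that $J$ is not empty. We first place $|J|$ approximate copies of the configuration of Proposition \ref{model} near $x$, at different scales.

For $a\in A_x(L)$ choose a section $f_a$ with initial term $z^a$. Let $\lambda$ be a vector of positive integers such that $\lambda\cdot a<\lambda\cdot c$ whenever $a\in A_x(L)$ and $c>a$. These inequalities persist under small perturbations of $\lambda$. So for a large integer $T$, the vectors $u_\beta=T\lambda-2\beta$, $\beta\in J$, have positive entries and satisfy the same inequalities. Consider the convex function
\[
\varphi(a)=\sum_{i=1}^n\sum_{j\geq1}\max\{0,\,2a_i-2j(b_i+1)+1\}.
\]
The function $\varphi(a)-2\beta\cdot a$ attains its minimum $m_\beta$ over $\N^n$ exactly on $Q_\beta$. For small $t>0$ put $f_{a,t}=t^{\varphi(a)-T\lambda\cdot a}f_a$. For any section $f$ of $L$ and $\beta\in J$ put
\[
f^\beta(z)=t^{-m_\beta}z^{-a_\beta}f(t^{u_\beta}z),\qquad\text{where }t^uz=(t^{u_1}z_1,\dots,t^{u_n}z_n).
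\]
This is the expression of $f$ in a rescaled chart and a new trivialization. By the choice of $u_\beta$, as $t\to0$ we have
\[
f_{a,t}^\beta=t^{\varphi(a)-2\beta\cdot a-m_\beta}\big(z^{a-a_\beta}+O(t)\big),
\]
uniformly on compact subsets of $(\C^*)^n$. Define linear maps $\iota_\beta:P_{\mathbf b}\to H^0(L)$ by $z^c\mapsto f_{a_\beta+c,t}$. For $f\in P_{\mathbf b}$ we then have
\begin{equation}\label{limit}
(\iota_\beta f)^\beta\to f,\qquad(\iota_\beta f)^{\beta'}\to0\quad\text{for }\beta'\neq\beta.
\end{equation}

Set $\tilde s_i=\sum_{\beta\in J}\iota_\beta s_i$ and $\tilde v_j=\sum_{\beta\in J}\iota_\beta v_j$. By (\ref{limit}) and the implicit function theorem, for every $\beta\in J$ and $y\in\Sigma_0$ the sections $\tilde s_i$ have a transverse common zero $t^{u_\beta}y_{\beta,t}$, with $y_{\beta,t}\to y$. For small $t$ these points are distinct, because the $u_\beta$ are distinct and $\Sigma_0\subset(\C^*)^n$. They are not base points of $|L|$, because $(\iota_\beta1)^\beta\to1$. Let $\Sigma_1$ be the set of these points, and consider the map
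\begin{equation}\label{evaluation}
H^0(L)^{\oplus l}\longrightarrow\bigoplus_{y\in\Sigma_1}(L_y^{\otimes n})^{\oplus l'},\qquad f\longmapsto\big(\Phi(\tilde v(y))f(y)\big)_y.
\end{equation}
Compose it with the maps $\iota_\beta$ and use the above trivializations. By (\ref{limit}), the result converges to the direct sum of $|J|$ copies of the map in Proposition \ref{model}(ii). Thus, for a fixed small $t$, the map (\ref{evaluation}) and its analogue for $\Phi^T$ both have rank at least
\[
m:=(1-\eta)\,r\,n!\,|J|\dim P_{\mathbf b}.
\]
This remains true after a small perturbation of the $\tilde s_i$, with the points of $\Sigma_1$ moving accordingly. We may therefore assume that $\tilde s_1,\dots,\tilde s_n$ are general in $H^0(L)$.

We now apply the residue theorem. Let $X'\to X$ be a resolution of the base ideal of $|L|$ which is an isomorphism outside the base locus. Let $L'$ be the moving part, so that $H^0(L')=H^0(L)$ and $(L')^n\leq\vol(L)$. The bundle $K_{X'}-L'$ has a non-zero section $\omega$. By Bertini's theorem, the $\tilde s_i$ cut out on $X'$ a reduced set $\Sigma\supseteq\Sigma_1$ of $(L')^n$ points, at which $\omega$ does not vanish. Trivialize $L'$ at these points. For $F\in H^0((n+1)L')$, the local residues of the meromorphic $n$-form $\omega F/(\tilde s_1\cdots\tilde s_n)$ add up to zero, see Section 5.1 in \cite{GH}. Hence there are constants $\gamma_y\neq0$ such that
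\begin{equation}\label{residue}
\sum_{y\in\Sigma}\gamma_yF(y)=0\qquad\text{for all }F\in H^0((n+1)L').
\end{equation}

Write $\Phi_y=\Phi(\tilde v(y))$. The formula
\[
\big\langle(\Phi_y\xi_y)_y,(\Phi_y^T\zeta_y)_y\big\rangle=\sum_{y\in\Sigma}\gamma_y\,\zeta_y^T\Phi_y\xi_y
\]
defines a perfect pairing between $\bigoplus_{y\in\Sigma}\operatorname{Im}\Phi_y$ and $\bigoplus_{y\in\Sigma}\operatorname{Im}\Phi_y^T$. These two spaces have dimension at most $r|\Sigma|$. The images of $H^0(L)^{\oplus l}$ in the first and of $H^0(L)^{\oplus l'}$ in the second have dimension at least $m$. They are orthogonal by (\ref{residue}), since $g^T\Phi(\tilde v)f$ is a section of $(n+1)L'$ for all vectors $f$ and $g$ of sections of $L'$. Therefore $2m\leq r|\Sigma|\leq r\vol(L)$, as claimed.
\end{pf}

It remains to check that a large Seshadri constant forces most of $A_x(L)$ to be filled by boxes.

\begin{pf}[Proof of Theorem \ref{main}]
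We may assume $\delta<1$. Fix the data of Proposition \ref{model} for $\eta=\delta/4$, and let $N>n$. Separation of jets is a Zariski open condition. So we can move $x$ to a point where Lemma \ref{staircase} applies and where $\epsilon(\|L\|;x)>N-1$. Put $A=A_x(L)$ and $A^i=A\cap\{a_i=0\}$. Lemma \ref{count} with $D=L$, $e_i=N-n$ and $e_j=1$ for $j\neq i$ gives
\[
n!\,(N-n)\,|A^i|\leq2^n\vol(L).
\]

If $a\in\N^n$ and $a+\mathbf b\in A$, then by Lemma \ref{staircase} the whole box containing $a$ lies in $A$. Hence $|J|\dim P_{\mathbf b}$ is at least the number of $c\in A$ with $c_i\geq b_i$ for all $i$. By the same lemma, at most $b_i|A^i|$ elements of $A$ have $c_i<b_i$. Thus
\[
h^0(L)=|A|\leq|J|\dim P_{\mathbf b}+\sum_ib_i|A^i|.
\]
Combining this with Proposition \ref{boxes}, we get
\[
n!\,h^0(L)\leq\Big(\frac1{2-\delta/2}+\frac{2^n(b_1+\dots+b_n)}{N-n}\Big)\vol(L).
\]
The vector $\mathbf b$ depends only on $n$ and $\delta$. It suffices to choose $N$ so large that the factor in parentheses is at most $1/(2-\delta)$.
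\end{pf}

\begin{pf}[Proof of Theorem \ref{geography}]
By the theorem of Hacon--McKernan, Takayama and Tsuji \cite{HM,Tak,Tsu}, there is an integer $m$, depending only on $n$, such that $|mK_X|$ defines a birational map $\phi$. The statement is birationally invariant, so we may assume that the moving part $H$ of $|mK_X|$ is base point free. Let $N=N(n,\delta)$. By Theorem \ref{main}, for general $x$ we have
\[
\epsilon(H;x)=\epsilon(\|H\|;x)\leq m\,\epsilon(\|K_X\|;x)<mN.
\]
Put $d_0=(nmN)^n$. By Theorem \ref{EKL}, the positive dimensional irreducible subvarieties $Z$ with $H^{\dim Z}\cdot Z\leq d_0$ are not all contained in any one countable union of proper subvarieties.

Let $x$ be a point of such a $Z$ which lies in the open set where $\phi$ is an isomorphism onto its image. Cutting $\phi(Z)$ with general hyperplanes through $\phi(x)$, we find an irreducible curve of degree at most $d_0$ through $\phi(x)$. The union of all irreducible curves of degree at most $d_0$ in $\phi(X)$ is constructible. We have shown that it is dense, so it contains a dense open set. These curves have geometric genus at most $d_0^2/2$, and their strict transforms prove the theorem.
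\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of large fundamental groups}\label{large}
%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $q_k:X_k\to X$ is a generically large tower with limit $\hat X$. We first record the generic version of the main theorem of \cite{DD}. The volume estimate in its proof is the one of Proposition 3.3 in \cite{DD}.

\begin{lem}\label{growth}
Let $H$ be an ample line bundle on $X$ and let $x_k\in X_k$ be very general. Then $\epsilon(q_k^*H;x_k)\to\infty$.
\end{lem}

\begin{pf}
Fix a K\"ahler form in $c_1(H)$ and pull it back to all the covers. The deck group of $\hat X\to X$ acts freely, properly discontinuously and cocompactly, and the images of the $\Gamma_k$ are nested normal subgroups with trivial intersection. Hence there are radii $r_k\to\infty$ such that $\hat X\to X_k$ is injective on all balls of radius $r_k$.

Let $Z\subseteq X_k$ be an irreducible subvariety of dimension $d\geq1$ which does not map into the countable union of Definition \ref{tower}. Then $Z$ is not contained in a ball of radius $r_k$, since otherwise it would lift to a compact subvariety of $\hat X$. As $Z$ is connected, it passes through the centers of at least $r_k/3-1$ disjoint unit balls. By Lelong's inequality and the compactness of $X$, the volume of $Z$ in each of these balls is bounded below by a positive constant independent of $k$ and $Z$. So $(q_k^*H)^d\cdot Z\to\infty$ uniformly in $Z$, and Theorem \ref{EKL} applies.
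\end{pf}

\begin{pf}[Proof of Theorem \ref{covers}]
Recall that $\vol(q_k^*D)=\vol(D)\deg q_k$ for every $\Q$-divisor $D$. Moreover $K_{X_k}-q_k^*L=q_k^*(K_X-L)$ is effective.

Suppose first that $L$ is big, and write $mL\sim H+E$ with $H$ ample and $E$ effective. For very general $x_k$ we have $m\,\epsilon(\|q_k^*L\|;x_k)\geq\epsilon(q_k^*H;x_k)$, and this tends to infinity by Lemma \ref{growth}. Given $\delta>0$, Theorem \ref{main} then shows that
\[
\vol(L)\deg q_k\geq(2-\delta)\,n!\,h^0(q_k^*L)
\]
for all large $k$. We let $k\to\infty$ and then $\delta\to0$.

If $L$ is not big, fix an ample $H$ and a rational number $\delta>0$. For large $k$ we have $\epsilon(\delta q_k^*H;x_k)>n$. Lemma \ref{count} with all $e_i=1$ gives
\[
n!\,h^0(q_k^*L)\leq\vol(L+\delta H)\deg q_k.
\]
By continuity of the volume, $\vol(L+\delta H)\to0$ as $\delta\to0$. So both sides of the asserted inequality vanish.
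\end{pf}

\begin{pf}[Proof of Corollary \ref{chi}]
Fix a K\"ahler metric on $X$. We recall the standard argument showing that $h^{p,0}(X_k)=o(\deg q_k)$ when $\hat X$ has no non-zero $L^2$ holomorphic $p$-form.

Suppose that $h^{p,0}(X_k)\geq c\deg q_k$ for some $c>0$ and infinitely many $k$. For an orthonormal basis $\{\alpha_i\}$ of $H^0(\Omega^p_{X_k})$, the mean value of $\sum|\alpha_i|^2$ is then bounded away from zero. Evaluation at a point has rank at most $\binom np$. Hence there are points $y_k\in X_k$ and holomorphic forms $\psi_k$ of $L^2$ norm one with $|\psi_k(y_k)|\geq c'>0$. After a deck transformation, $y_k$ lies in the image of a fixed compact subset of $\hat X$. Every compact subset of $\hat X$ embeds in $X_k$ for large $k$. By Montel's theorem and Fatou's lemma, a subsequence of the pull backs of the $\psi_k$ converges to a non-zero $L^2$ holomorphic $p$-form on $\hat X$, a contradiction.

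Now we have
\[
\chi(K_X)\deg q_k=\sum_{p=0}^n(-1)^{n-p}h^{p,0}(X_k)\leq p_g(X_k)+o(\deg q_k),
\]
and the inequality follows from Theorem \ref{covers}.

In case (a) the group $\pi_1(X)$ is residually finite by Malcev's theorem. So in both cases there is a tower whose limit is the universal cover. It is generically large, by assumption in case (a), and in case (b) because the K\"ahler form becomes exact on the universal cover. Finally, this cover has no non-zero $L^2$ holomorphic $p$-form for $p<n$. In case (a) this is the vanishing theorem of Deng and Wang \cite{DW}. In case (b) it is due to Gromov \cite{Gro}, Jost--Zuo \cite{JZ} and Cao--Xavier \cite{CX}.
\end{pf}

%%%%%%%%%%%%%%%%%%%%
\end{document}
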